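\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem*{alg}{The Counting Algorithm}

\newcommand\eps{\varepsilon}
\newcommand\cR{\mathcal{R}}
\newcommand\cB{\mathcal{B}}
\newcommand\cF{\mathcal{F}}
\newcommand\cP{\mathcal{P}}
\newcommand\one{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{An exponential improvement for Ramsey multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ramsey multiplicity constant $c_t$ is the least possible proportion of monochromatic copies of $K_t$ in a red-blue colouring of a large complete graph. We prove that
$$c_t \ge \big( 3/\sqrt{2} \big)^{-t^2 - O(t)}.$$
Since $3/\sqrt2 < 2.122$, this confirms Conlon's conjecture that the base $C \approx 2.18$ in his bound from 2007 can be lowered. We also show that every red-blue colouring of $K_n$, with $n$ large, contains at least $n^{(1/4+\eps)\log_2 n}$ monochromatic cliques, for some constant $\eps > 0$.
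\end{abstract}

\maketitle

\section{Introduction}

The Ramsey multiplicity constant $c_t$ is the limit, as $n \to \infty$, of the minimum proportion of the copies of $K_t$ that are monochromatic in a red-blue colouring of $E(K_n)$. Goodman~\cite{G59} proved in 1959 that $c_3 = 1/4$, and in 1962 Erd\H{o}s~\cite{E62} showed that
\begin{equation}\label{eq:Erdos}
\binom{R(t)}{t}^{-1} \le c_t \le 2^{1 - \binom{t}{2}},
\end{equation}
where $R(t)$ is the diagonal Ramsey number. He conjectured that the upper bound, given by a random colouring, is sharp. Thomason~\cite{T89} disproved this for every $t \ge 4$, but the known constructions gain only a constant factor. For recent work on small values of $t$, and further history, see~\cite{EF,PPSS}.

Combined with the bound $R(t) \le 4^t$ of Erd\H{o}s and Szekeres~\cite{ESz}, the first inequality in~\eqref{eq:Erdos} gives $c_t \ge 4^{-t^2}$. This stood until 2007, when Conlon~\cite{C12} found a counting version of the Erd\H{o}s--Szekeres argument, and proved that
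$$c_t \ge C^{-(1+o(1))t^2},$$
where $C \approx 2.18$ is defined by a differential equation. He conjectured that $C$ can be replaced by $C - \eps$ for some $\eps > 0$, and expected this to be about as hard as showing that $R(t) \le (4-\eps)^t$. The latter bound has since been proved by Campos, Griffiths, Morris and Sahasrabudhe~\cite{CGMS}, and refinements of their method (see~\cite{GNNW,LW,CFW}) have led to $R(t) \le 3.4451^t$. However, to improve on Conlon's bound using~\eqref{eq:Erdos} one would need a base smaller than $C$, and his bound has remained the best known (see~\cite{EF}).

Our main theorem confirms Conlon's conjecture.

\begin{theorem}\label{thm:main}
We have
$$c_t \ge \bigg( \frac{3}{\sqrt{2}} \bigg)^{-t^2 - O(t)}.$$
In particular, $c_t \ge 2.122^{-t^2}$ for all sufficiently large $t$.
\end{theorem}

The constant $3/\sqrt2$ is not quite the limit of the method; it was chosen so that the numerical part of the proof can be checked by hand. The correct base, which is at least $\sqrt 2$, remains unknown.

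One can also count the monochromatic cliques of all sizes together. A random colouring of $E(K_n)$ has $n^{(1/2+o(1))\log_2 n}$ of them. Sz\'ekely~\cite{Sz84} proved that there are always at least $n^{0.157\log_2 n}$, and Feige, Kenyon and Kogan~\cite{FKK} improved this to $n^{(1/4-o(1))\log_2 n}$. The constant $1/4$ is what one obtains by counting the possible runs of the Erd\H{o}s--Szekeres argument. Our second theorem shows that it is not sharp.

\begin{theorem}\label{thm:total}
There exists $\eps > 0$ such that, for all sufficiently large $n$, every red-blue colouring of $E(K_n)$ contains at least
$$n^{(1/4 + \eps)\log_2 n}$$
monochromatic cliques.
\end{theorem}

Both proofs use books. A \emph{blue book} $(B,Y)$ consists of a blue clique $B$, the spine, and a set $Y$ of common blue neighbours of $B$, the pages. The key idea of~\cite{CGMS} is to grow the spine by Erd\H{o}s--Szekeres steps inside a separate set $X$, while controlling the density between $X$ and $Y$. If a step in the colour of the book would lower this density, then a step in the other colour boosts it. As a result, $Y$ shrinks much more slowly than $X$.

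When bounding $R(t)$ it is enough that $X$ does not run out. Here, however, the size of $X$ at each step is a factor in the number of cliques that we find, and we do not know in advance in which colour we will be counting. We must therefore keep to three budgets at once: one for red cliques in $X$, one for spines, and one for pages. Our main task is to design a version of the Book Algorithm of~\cite{CGMS} that does this.

We use several further ideas from earlier work. Gupta, Ndiaye, Norin and Wei~\cite{GNNW} replaced the explicit tracking of the density by a potential function, and Lu and Wang~\cite{LW} used unequal weights for $|X|$ and $|Y|$. The potential used below, an operator norm, appears in the work of Chen, Fan and Wang~\cite{CFW}, and Lemma~\ref{lem:step} is a counting variant of their Claim~2.1. Our rule for changing the weights comes from the proof of Blackwell's approachability theorem~\cite{B56}. Lemma~\ref{lem:ESz} and the thresholds in Section~\ref{sec:main} are explicit forms of arguments of Conlon~\cite{C12}. We give full proofs of the versions that we need.

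\section{An outline of the proof}\label{sec:outline}

This section is an informal description of the proof of Theorem~\ref{thm:main}.

\subsection{Balanced and unbalanced colourings}

Suppose that neither colour has density more than $q$ in any of the sets that we meet. We can then take Erd\H{o}s--Szekeres steps in the two colours at the same rate, losing a factor of $q(1-q)$ for each pair of steps, and this gives a proportion of about $(q(1-q))^{t^2/2}$ monochromatic copies of $K_t$. Conlon's bound has this form, with $q \approx 0.7$. Theorem~\ref{thm:main} corresponds to $q = 2/3$, so our task is to deal with colourings in which one colour, say blue, has density at least about $2/3$. For these we will obtain a proportion $e^{-3t^2/4}$, which suffices since $e^{3/4} < 3/\sqrt2$.

\subsection{Two moves}

We build a red clique $A$ and a blue book $(B,Y)$ from vertices of a set $X$ that is joined to $A$ in red and to $B$ in blue. In each step we choose a central vertex $v \in X$, and make one of the following moves.

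\medskip
\noindent\textbf{Blue steps:} We add $v$ to $B$, and intersect both $X$ and $Y$ with $N_B(v)$.

\medskip
\noindent\textbf{Red steps:} We add $v$ to $A$, and intersect $X$ with $N_R(v)$.

\medskip
Our red steps play the role of the density-boost steps of~\cite{CGMS} (where the colours are reversed). Rather than passing to $Y \cap N_B(v)$, we put weights on the vertices of $Y$, and move three fifths of the weight onto $N_B(v)$. This gives three fifths of the boost for about a quarter of the cost. The weights are hidden in a single quantity, the score of the pair $(X,Y)$.

\subsection{Three budgets}

We stop when $|A| = t$ or $|B| = 0.82t$. In the first case we need to have had many choices for $A$. In the second we need many choices for $B$ and a large set $Y$, inside which we finish using Conlon's argument. The score controls only one linear combination of $\log|X|$ and $\log|Y|$, but we are free to choose which. We therefore run the algorithm in short rounds, and in each round we weight the three budgets in proportion to the amounts by which they are overspent.

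\subsection{Organisation of the paper}

We define the algorithm in Section~\ref{sec:alg}, and analyse it in Sections~\ref{sec:step}--\ref{sec:budget}. In Section~\ref{sec:pages} we count cliques in the pages, and in Section~\ref{sec:unbalanced} we deduce our bound for unbalanced colourings. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{thm:total} in Section~\ref{sec:total}, which can be read independently. A short calculation is left to Appendix~\ref{app}.

\section{The Counting Algorithm}\label{sec:alg}

In Sections~\ref{sec:alg}--\ref{sec:main} logarithms are natural, and $V$ is the vertex set of a red-blue coloured complete graph with an arbitrarily coloured loop at each vertex. Thus $N_R(v)$ and $N_B(v)$ partition $V$. For $X \subset V$, let $\cR_k(X)$ be the number of sequences $(v_1,\dots,v_k) \in X^k$ such that $v_iv_j$ is red for all $i < j$. Then $\cR_0(X) = 1$ and
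\begin{equation}\label{eq:rec}
\cR_k(X) = \sum_{v \in X} \cR_{k-1}\big( X \cap N_R(v) \big).
\end{equation}
For non-empty $X$ set $r_k(X) = \cR_k(X)/|X|^k$, and note that this is non-increasing in $k$. Define $\cB_k(X)$ and $b_k(X)$ in the same way for blue. We write $N_R(A)$ and $N_B(A)$ for the common neighbourhoods of a sequence $A$ (both equal $V$ if $A$ is empty), and $d(X,Y)$ for the proportion of pairs in $X \times Y$ that are blue. The sets $X$ and $Y$ need not be disjoint.

Let $C_0$ be a large absolute constant, let $\eps > 0$ be sufficiently small, let $M$ be sufficiently large in terms of $\eps$, and let $t$ be a multiple of $50$ that is sufficiently large in terms of $\eps$ and $M$. In Sections~\ref{sec:alg}--\ref{sec:budget} the constants implicit in $O(\cdot)$ do not depend on $\eps$, $M$, $t$ or the colouring. Set
$$N = \lceil \eps^4 t \rceil, \qquad \delta = \frac{\eps^5}{3}, \qquad \tau = \frac35 \qquad \text{and} \qquad \Lambda = \frac{13}{15}\log\frac{13}{10} + \frac{2}{15}\log\frac25 = 0.105210\ldots.$$

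Given $x,y \in [\eps,2]$ and $q \in [2/3 - 2\eps,2/3]$, define $p$ and $p'$ by $1/p = 1 - x/M$ and $1/p' = 1 - y/M$. For functions $f,g \colon V \to [0,\infty)$, set
$$\langle f,g \rangle = \sum_{v,w \in V} f(v) g(w) \big( \one[vw \text{ is blue}] - q \big).$$
Let $\Psi(X,Y) \ge 0$ be the maximum of $\langle f,g \rangle$ over all such functions, supported on $X$ and $Y$ respectively, with $\|f\|_p \le 1$ and $\|g\|_{p'} \le 1$. (Norms are with respect to counting measure.) The \emph{score} of $(X,Y)$ is $\Phi(X,Y) = \Psi(X,Y)^M$. Taking $f$ and $g$ constant on $X$ and $Y$, we see that
\begin{equation}\label{eq:initial}
d(X,Y) \ge q + \delta \qquad \Rightarrow \qquad \Phi(X,Y) \ge \delta^M |X|^x |Y|^y.
\end{equation}

We next specify the prices that we will pay for blue and red steps. A \emph{tariff} is a quadruple $(x,y,c_B,c_R)$ of non-negative reals such that
\begin{equation}\label{def:tariff}
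\tau\alpha \Big( x \log\frac1\alpha + y \log\frac32 - c_B \Big) + \beta \Big( x \log\frac1\beta + y\Lambda - c_R \Big) \le 0
\end{equation}
for all $\alpha,\beta \ge 0$ with $\alpha + \beta = 1$, where $0 \log(1/0) = 0$. Non-negative linear combinations of tariffs are tariffs. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:calc}
There exist continuous, piecewise linear, non-negative functions $G_R$ on $[0,1]$ and $G_B$ on $[0,0.82]$, with $\int G_R < 0.3763$ and $\int G_B < 0.32$, such that
$$Q_1 = \big( a,\, 0,\, 0.455,\, G_R(a) \big) \qquad \text{and} \qquad Q_2 = \big( b,\, 0,\, G_B(b),\, 0.288 \big)$$
are tariffs for all $a \in [0,1]$ and $b \in [0,0.82]$. So are $Q_3 = \big( 0,1,\log\frac32,\Lambda \big)$ and $Q_0 = (1,1,2,2)$.
\end{lemma}

The tariffs $Q_1$, $Q_2$ and $Q_3$ correspond to our three budgets, and the vector $Z \in \mathbb{R}^3$ below records by how much they are overspent. We write $Z^+$ for its coordinatewise positive part.

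\begin{alg}
Suppose that $d(V,V) \ge 2/3 - \eps$. Set $X = Y = V$, $Z = 0$ and $q = 2/3 - \eps$, and let $A$ and $B$ be empty sequences. We repeat the following \emph{round} until either $|A| = t$ or $|B| = 0.82t$.
\begin{enumerate}[label=\arabic*., ref=\arabic*]
\item\label{S1} The tariff: Decrease $q$ by $\delta$, and set $a = 1 - |A|/t$ and $b = 0.82 - |B|/t$. Let $\omega = Z^+/\|Z^+\|_1$, or $\omega = (1,0,0)$ if $Z^+ = 0$, and set
$$(x,y,c_B,c_R) = \omega_1 Q_1 + \omega_2 Q_2 + \omega_3 Q_3 + \eps Q_0.$$
These values of $x$, $y$ and $q$ define the score throughout the round.\smallskip
\item\label{S2} The central vertex: Let $P$ be the set of $v \in X$ that satisfy at least one of
\begin{align}
\Phi\big( X \cap N_B(v), Y \cap N_B(v) \big) & \ge e^{-c_B - C_0\eps}\, \Phi(X,Y), \label{eq:blue}\\
\Phi\big( X \cap N_R(v), Y \big) & \ge e^{-c_R - C_0\eps}\, \Phi(X,Y). \label{eq:red}
\end{align}
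Choose $v \in P$ such that
\begin{equation}\label{eq:typical}
\begin{aligned}
\cR_{t-|A|}\big( N_R(A) \big) & \ge \tfrac13 |P| \cdot \cR_{t-|A|-1}\big( N_R(A) \cap N_R(v) \big), \\
\cB_{t-|B|}\big( N_B(B) \big) & \ge \tfrac13 |P| \cdot \cB_{t-|B|-1}\big( N_B(B) \cap N_B(v) \big).
\end{aligned}
\end{equation}
\item\label{S3} Blue or red step: If~\eqref{eq:blue} holds, then append $v$ to $B$, and update
$$X \to X \cap N_B(v) \qquad \text{and} \qquad Y \to Y \cap N_B(v).$$
Otherwise append $v$ to $A$, and update $X \to X \cap N_R(v)$. If $|A| = t$, or $|B| = 0.82t$, or $N$ vertices have been appended in this round, then go to Step~\ref{S4}. If not, go to Step~\ref{S2}.\smallskip
\item\label{S4} Regularisation: Replace $X$ and $Y$ by non-empty subsets $X'$ and $Y'$ that maximise $|X'|^x|Y'|^y$ subject to $d(X',Y') \ge q$.\smallskip
\item\label{S5} The accounts: Suppose that the round contained $i$ blue and $j$ red steps, and that over the whole round $|X|$ and $|Y|$ were multiplied by $e^{-\xi}$ and $e^{-\eta}$, respectively. Update $Z \to Z + z$, where
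$$z_k = Q_k \cdot (\xi,\eta,-i,-j) \qquad \text{for each } k \in \{1,2,3\}.$$
\end{enumerate}
\end{alg}

At all times we have $X \subset N_R(A) \cap N_B(B)$ and $Y \subset N_B(B)$. There are at most $3t/N \le 3\eps^{-4}$ rounds, so $q \ge 2/3 - 2\eps$ throughout. Moreover, $x,y \in [\eps,2]$ and $c_B,c_R = O(1)$. By~\eqref{eq:rec} and Markov's inequality, each condition in~\eqref{eq:typical} fails for at most a third of the vertices of $P$, so $v$ exists whenever $P$ is non-empty. We will show in Lemma~\ref{lem:round} that $P$ is never empty, and that Step~\ref{S4} is always possible.

\section{There are many central vertices}\label{sec:step}

In this section we prove the following lemma, which contains the density-boost argument. We fix a round, and hence values of $x$, $y$, $c_B$, $c_R$ and $q$.

\begin{lemma}\label{lem:step}
If\/ $\Phi(X,Y) > 0$, then the set $P$ in Step~\ref{S2} satisfies
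$$|P|^x |Y|^y \ge \Phi(X,Y).$$
\end{lemma}

Write $\Psi = \Psi(X,Y) > 0$, and let $f$ and $g$ attain this maximum. Both have norm $1$, so $\mu = f^p$ and $\nu = g^{p'}$ are probability measures on $X$ and $Y$. Since $f$ is optimal given $g$, and vice versa, the equality case of H\"older's inequality gives
\begin{equation}\label{eq:marginals}
\langle f\one_S, g \rangle = \Psi \mu(S) \qquad \text{and} \qquad \langle f, g\one_S \rangle = \Psi \nu(S)
\end{equation}
for every $S \subset V$. We first show that many vertices have large blue degree with respect to $\nu$.

\begin{obs}\label{obs:pool}
The set $P' = \{ v \in X : \nu(N_B(v)) \ge q \}$ satisfies $|P'|^x|Y|^y \ge \Phi(X,Y)$.
\end{obs}

\begin{proof}
If $g(w) > 0$, then $\langle f,\one_{\{w\}} \rangle = \Psi \nu(w)/g(w) = \Psi \nu(w)^{y/M}$, by~\eqref{eq:marginals}. Hence, by convexity,
$$\sum_{v \in X} f(v) \big( \nu(N_B(v)) - q \big) = \langle f,\nu \rangle = \Psi \sum_{w \in Y} \nu(w)^{1 + y/M} \ge \Psi |Y|^{-y/M}.$$
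The left-hand side is at most $\sum_{v \in P'} f(v) \le |P'|^{x/M}$, by H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
It suffices to show that $P' \subset P$, so suppose that $v \in P' \setminus P$. Set
$$X_B = X \cap N_B(v), \qquad X_R = X \cap N_R(v) \qquad \text{and} \qquad Y_B = Y \cap N_B(v),$$
and let $\alpha = \mu(X_B)$, $\beta = \mu(X_R) = 1 - \alpha$ and $\pi = \nu(Y_B) \ge q$. We move weight onto $Y_B$ using the function
$$h = 1 - \tau + \frac{\tau}{\pi} \one_{Y_B}.$$
By~\eqref{eq:marginals}, we have
$$\frac{\tau}{\pi} \langle f\one_{X_B}, g\one_{Y_B} \rangle + \langle f\one_{X_R}, gh \rangle = \frac{\tau}{\pi} \langle f, g\one_{Y_B} \rangle + (1-\tau) \langle f\one_{X_R}, g \rangle = (\tau\alpha + \beta)\Psi.$$
Thus any loss between $X_B$ and $Y_B$ is recovered between $X_R$ and the reweighted set $Y$. Bounding the two terms on the left using the definitions of $\Psi(X_B,Y_B)$ and $\Psi(X_R,Y)$, and recalling that~\eqref{eq:blue} and~\eqref{eq:red} both fail, we obtain
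\begin{equation}\label{eq:key}
\tau\alpha + \beta \le \tau \alpha^{1 - x/M} q^{-y/M} e^{-(c_B + C_0\eps)/M} + \beta^{1 - x/M} \|gh\|_{p'} \, e^{-(c_R + C_0\eps)/M}.
\end{equation}

To bound $\|gh\|_{p'}$, set $\varphi(s) = s\log s$, and note that
$$\sum_{w} \nu(w) \varphi(h(w)) = \varphi(1-\tau) + \pi \Big( \varphi\big( 1 - \tau + \tau/\pi \big) - \varphi(1-\tau) \Big).$$
This is decreasing in $\pi$, since $\varphi$ is convex, and it equals $\Lambda$ when $\pi = 2/3$. It is therefore at most $\Lambda + O(\eps)$. Since $2/5 \le h \le 2$, the $\nu$-mean of $h$ is $1$, and $p' = 1 + y/M + O(M^{-2})$, it follows that
$$\|gh\|_{p'} \le \sum_w \nu(w) h(w)^{p'} \le 1 + \frac{y\Lambda + O(\eps)}{M} + O(M^{-2}).$$

We also have $\log(1/q) = \log\frac32 + O(\eps)$, and $s^{1-x/M} = s + (x/M) s\log(1/s) + O(M^{-2})$ uniformly for $s \in [0,1]$. Expanding the right-hand side of~\eqref{eq:key} and applying~\eqref{def:tariff}, we deduce that
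$$0 \le (\tau\alpha + \beta) \cdot \frac{O(\eps) - C_0\eps}{M} + O(M^{-2}),$$
where the implicit constants do not depend on $C_0$, since $C_0\eps \le 1$. As $\tau\alpha + \beta \ge 3/5$, this contradicts our choice of $C_0$ and $M$.
\end{proof}

\section{Bounding the cost of a round}\label{sec:round}

Our next aim is to convert the bounds on the score into bounds on the sizes of sets.

\begin{lemma}\label{lem:round}
Every round of the algorithm can be completed, and satisfies
\begin{equation}\label{eq:round}
x\xi + y\eta \le c_B i + c_R j + O(\eps N).
\end{equation}
In particular, $0 \le \xi,\eta = O(N/\eps)$. Moreover, if $X^*$ is the set $X$ at the start of the round, then $|P| \ge e^{-O(N/\eps)} |X^*|$ in each step of the round.
\end{lemma}

We will use the following lemma, which shows that regularisation costs little.

\begin{lemma}\label{lem:reg}
If\/ $\Phi(X,Y) > 0$, then there exist non-empty sets $X' \subset X$ and $Y' \subset Y$ with $d(X',Y') \ge q$ and
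$$\Phi(X,Y) \le \eps^{-4} \big( |X|^x|Y|^y \big)^{\eps} \big( |X'|^x|Y'|^y \big)^{1-\eps}.$$
\end{lemma}

\begin{proof}
There is a blue pair in $X \times Y$, so we may define $\Theta$ to be the maximum of $|X'|^x|Y'|^y$ over all pairs of non-empty subsets with $d(X',Y') \ge q$. Set $\kappa = (1-\eps)/M$. For all $S \subset X$ and $S' \subset Y$ we have
\begin{equation}\label{eq:sets}
\langle \one_S,\one_{S'} \rangle \le \Theta^{\kappa} |S|^{1-\kappa x} |S'|^{1-\kappa y},
\end{equation}
since the left-hand side is at most $|S||S'|$, and is positive only if $|S|^x|S'|^y \le \Theta$.

Let $f$ and $g$ attain $\Psi(X,Y)$, let $f_1 \ge \dots \ge f_{|X|}$ be the values of $f$ on $X$, and set $f_{|X|+1} = 0$. Then $f = \sum_k (f_k - f_{k+1}) \one_{S_k}$ for some sets $S_k \subset X$ with $|S_k| = k$. By partial summation and H\"older's inequality,
$$\sum_{k} (f_k - f_{k+1}) k^{1 - \kappa x} \le \sum_k f_k \, k^{-\kappa x} \le \bigg( \sum_{k=1}^{|X|} k^{\eps - 1} \bigg)^{x/M} \le \bigg( \frac{|X|^\eps}{\eps} \bigg)^{x/M}.$$
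Decomposing $g$ in the same way and applying~\eqref{eq:sets}, we obtain
$$\Psi(X,Y) \le \Theta^\kappa \big( |X|^\eps/\eps \big)^{x/M} \big( |Y|^\eps/\eps \big)^{y/M}.$$
The lemma follows on taking $M$th powers, since $x + y \le 4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $(X^*,Y^*)$ be the pair at the start of the round. We have $d(X^*,Y^*) \ge q + \delta$, by Step~\ref{S4} of the previous round, or by assumption in the first round. By~\eqref{eq:initial}, \eqref{eq:blue} and~\eqref{eq:red}, after $i'$ blue and $j'$ red steps we therefore have
\begin{equation}\label{eq:score}
\Phi(X,Y) \ge \exp\big( - c_B i' - c_R j' - O(\eps N) \big) |X^*|^x |Y^*|^y,
\end{equation}
since $M\log(1/\delta) \le \eps N$. By Lemma~\ref{lem:step}, it follows that $|P|^x \ge e^{-O(N)}|X^*|^x$. Thus $P$ is non-empty, and it has the claimed size because $x \ge \eps$. Finally, by Lemma~\ref{lem:reg} and~\eqref{eq:score}, Step~\ref{S4} is possible, and
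$$(1-\eps)(x\xi + y\eta) \le c_B i + c_R j + O(\eps N).$$
Since $i + j \le N$, this implies~\eqref{eq:round}. The bounds on $\xi$ and $\eta$ follow since $x,y \ge \eps$.
\end{proof}

\section{The Budget Lemma}\label{sec:budget}

We now show that the algorithm keeps to all three budgets. Let $\Pi_R$ be the product of $|P|/|V|$ over all red steps of the algorithm, and let $\Pi_B$ be the same product over all blue steps.

\begin{lemma}[The Budget Lemma]\label{lem:budget}
At the end of the algorithm,
$$\Pi_R \ge e^{-0.7494t^2}, \qquad \Pi_B \ge e^{-0.608t^2} \qquad \text{and} \qquad |Y| \ge e^{-0.4377t}|V|.$$
\end{lemma}

The main step is to bound the vector $Z$, which we do using Blackwell's argument~\cite{B56}.

\begin{lemma}\label{lem:Z}
We have $\|Z^+\|_2 = O(\eps t)$ throughout the algorithm.
\end{lemma}

\begin{proof}
In each round $Q_0 \cdot (\xi,\eta,-i,-j) \ge -2N$. By~\eqref{eq:round} and our choice of tariff, it follows that $\omega \cdot z \le O(\eps N)$, and hence that $Z^+ \cdot z \le O(\eps N) \|Z^+\|_2$. Also $\|z\|_2 = O(N/\eps)$, by Lemma~\ref{lem:round}. Therefore
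$$\|(Z+z)^+\|_2^2 \le \|Z^+ + z\|_2^2 \le \|Z^+\|_2^2 + O(\eps N)\|Z^+\|_2 + O(N^2/\eps^2).$$
Let $\zeta$ be the largest value of $\|Z^+\|_2$ during the algorithm. Summing over at most $3t/N$ rounds gives
$$\zeta^2 \le O(\eps t)\zeta + O(tN/\eps^2) = O(\eps t)\zeta + O(\eps^2t^2),$$
and hence $\zeta = O(\eps t)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:budget}]
We use a subscript $k$ for the quantities associated with the $k$th round. Note that $\sum_k i_k \le 0.82t$ and $\sum_k j_k \le t$. In round $k$ the parameter $a$ decreases by $j_k/t = O(\eps)$, so $\sum_k G_R(a_k) j_k \le \big( \int G_R + O(\eps) \big) t$, since $G_R$ is non-negative and Lipschitz. The same argument applies to $G_B$. The three coordinates of Lemma~\ref{lem:Z} therefore give
\begin{align*}
\sum_k a_k\xi_k & \le \Big( 0.455 \cdot 0.82 + \int G_R + O(\eps) \Big) t, \\
\sum_k b_k\xi_k & \le \Big( \int G_B + 0.288 + O(\eps) \Big) t, \\
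\sum_k \eta_k & \le \Big( 0.82\log\frac32 + \Lambda + O(\eps) \Big) t.
\end{align*}
The bound on $|Y|$ follows, since $0.82\log\frac32 + \Lambda = 0.437691\ldots$ and $\eps$ is sufficiently small.

By Lemma~\ref{lem:round}, in each step of round $k$ we have
$$\log\big( |V|/|P| \big) \le \xi_1 + \dots + \xi_{k-1} + O(N/\eps).$$
At most $a_kt$ red steps and $b_kt$ blue steps take place after round $k$, and so
$$\log\frac{1}{\Pi_R} \le t\sum_k a_k\xi_k + O(\eps t^2) \qquad \text{and} \qquad \log\frac{1}{\Pi_B} \le t\sum_k b_k\xi_k + O(\eps t^2).$$
Since $0.455 \cdot 0.82 + 0.3763 = 0.7494$ and $0.32 + 0.288 = 0.608$, the remaining two bounds follow from the strict inequalities in Lemma~\ref{lem:calc}.
\end{proof}

\section{Counting cliques in the pages}\label{sec:pages}

If the algorithm completes the spine, then we will apply the following lemma to the pages.

\begin{lemma}\label{lem:pages}
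For every non-empty set $Y \subset V$, either
$$r_t(Y) \ge e^{-0.3122t^2} \qquad \text{or} \qquad b_{0.18t}(Y) \ge e^{-0.06t^2}.$$
\end{lemma}

We deduce it from a version of Conlon's counting argument~\cite{C12}. For integers $k,\ell \ge 0$ and $\lambda > 0$, define
$$E(k,\ell,\lambda) = \lambda\ell + \sum_{j=1}^k j \log\frac{1}{1 - e^{-\lambda/j}}.$$

\begin{lemma}\label{lem:ESz}
Let $k,\ell \ge 0$ be integers, and let $\lambda,\lambda',m,m' > 0$ be reals. If\/ $|Y| \ge m + m'$, then either
$$\cR_k(Y) \ge (m/2)^k e^{-E(k,\ell,\lambda)} \qquad \text{or} \qquad \cB_\ell(Y) \ge (m'/2)^\ell e^{-E(\ell,k,\lambda')}.$$
\end{lemma}

\begin{proof}
We use induction on $k + \ell$. The lemma is trivial if $k = 0$ or $\ell = 0$, so let $k,\ell \ge 1$, and set $\rho = e^{-\lambda/k}$ and $\rho' = e^{-\lambda'/\ell}$. Each $v \in Y$ has either at least $(1-\rho)m + \rho' m'$ red neighbours in $Y$, or at least $\rho m + (1-\rho')m'$ blue neighbours in $Y$. By symmetry, we may assume that at least half of the vertices of $Y$ are of the first kind.

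For each such $v$, apply the induction hypothesis to $Y \cap N_R(v)$, with $k - 1$, $(1-\rho)m$ and $\rho' m'$ in place of $k$, $m$ and $m'$. If the second alternative holds for some $v$, then
$$\cB_\ell(Y) \ge (\rho' m'/2)^\ell e^{-E(\ell,k-1,\lambda')} = (m'/2)^\ell e^{-E(\ell,k,\lambda')}.$$
Otherwise, by~\eqref{eq:rec},
$$\cR_k(Y) \ge \frac{m}{2} \bigg( \frac{(1-\rho)m}{2} \bigg)^{k-1} e^{-E(k-1,\ell,\lambda)} \ge (m/2)^k e^{-E(k,\ell,\lambda)},$$
as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pages}]
Apply Lemma~\ref{lem:ESz} with $m = m' = |Y|/2$, $k = \lambda = t$, $\ell = 0.18t$ and $\lambda' = t/50$. The function $s \mapsto -s\log(1 - e^{-1/s})$ is convex and tends to $0$ as $s \to 0$, and its values at $s = 1/5,\dots,5/5$ are at most
$$0.00136, \quad 0.03427, \quad 0.12561, \quad 0.27007 \quad \text{and} \quad 0.45868.$$
By the trapezium rule its integral over $[0,1]$ is at most $0.13213$, and therefore
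$$E(t,0.18t,t) \le \big( 0.31213 + o(1) \big) t^2.$$
Moreover, since $1/(1 - e^{-s}) \le 1 + 1/s$ for all $s > 0$, we have
$$E(0.18t,t,t/50) \le \frac{t^2}{50} + \sum_{j \le 0.18t} j\log 10 \le \big( 0.0574 + o(1) \big) t^2.$$
The remaining factors are at least $4^{-t}$, so the lemma follows.
\end{proof}

\section{An exponential improvement for unbalanced colourings}\label{sec:unbalanced}

We can now prove the bound promised in Section~\ref{sec:outline}. No assumption on $|V|$ is needed.

\begin{theorem}\label{thm:unbalanced}
There exist $\eps > 0$ and $t_0 \in \mathbb{N}$ such that if one of the colours has density at least $2/3 - \eps$ in $V \times V$, then
$$\max\big\{ r_t(V), b_t(V) \big\} \ge e^{-3t^2/4}$$
for every $t \ge t_0$.
\end{theorem}

\begin{proof}
By symmetry we may assume that the dense colour is blue. Since $r_t$ and $b_t$ are non-increasing in $t$, it suffices to prove the bound $e^{-0.7499t^2}$ when $t$ is a large multiple of $50$. Run the Counting Algorithm. Multiplying the inequalities~\eqref{eq:typical} over the red and the blue steps, respectively, we find that at the end
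\begin{equation}\label{eq:count}
r_t(V) \ge 3^{-t}\,\Pi_R \cdot \frac{\cR_{t-|A|}(N_R(A))}{|V|^{t-|A|}} \qquad \text{and} \qquad b_t(V) \ge 3^{-t}\,\Pi_B \cdot \frac{\cB_{t-|B|}(N_B(B))}{|V|^{t-|B|}}.
\end{equation}
If $|A| = t$, then $r_t(V) \ge 3^{-t}e^{-0.7494t^2}$, by Lemma~\ref{lem:budget}, and we are done.

Otherwise $|B| = 0.82t$, and we apply Lemma~\ref{lem:pages} to the final set $Y \subset N_B(B)$. If the first alternative holds, then by Lemma~\ref{lem:budget},
$$r_t(V) \ge \big( |Y|/|V| \big)^t \, r_t(Y) \ge e^{-(0.4377 + 0.3122)t^2} = e^{-0.7499t^2}.$$
If the second holds, then by~\eqref{eq:count} and Lemma~\ref{lem:budget},
$$b_t(V) \ge 3^{-t}\,\Pi_B \big( |Y|/|V| \big)^{0.18t} \, b_{0.18t}(Y) \ge 3^{-t} e^{-(0.608 + 0.079 + 0.06)t^2} \ge e^{-0.7499t^2},$$
as required.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:main}

To deduce Theorem~\ref{thm:main}, we take Erd\H{o}s--Szekeres steps close to the diagonal until we meet an unbalanced set. Let $\eps$ and $t_0$ be given by Theorem~\ref{thm:unbalanced}, and set $\Gamma = 3/\sqrt2$, noting that $\log\Gamma > 0.752$. For each $d \in \mathbb{Z}$, define
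$$\sigma_d = 2^{d/2} + 2^{-d/2} \qquad \text{and} \qquad \theta_d = \frac{\sigma_{d-1}}{\Gamma\sigma_d}.$$
Since $\sigma_{d-1} + \sigma_{d+1} = \Gamma\sigma_d$, we have $\theta_d + \theta_{-d} = 1$. Moreover, $\theta_d > 1/3$, and $\theta_d \to 1/3$ as $d \to \infty$. Fix $D \ge 1$ such that $\theta_D \le 1/3 + \eps/2$.

\begin{lemma}\label{lem:diagonal}
There exists a constant $C_1$ such that the following holds. Let $k,\ell \ge 0$ be integers, and set $s = k + \ell$ and $d = k - \ell$. If\/ $|d| \le D$, then for every non-empty set $X \subset V$,
$$\max\big\{ r_k(X), b_\ell(X) \big\} \ge F(s,d) := e^{-C_1s} \, \Gamma^{-s^2/4} \, \sigma_d^{-s/2}.$$
\end{lemma}

\begin{proof}
We use induction on $s$. The left-hand side is $1$ if $k = 0$ or $\ell = 0$, so let $k,\ell \ge 1$. If one of the colours has density at least $2/3 - \eps$ in $X \times X$, then we apply Theorem~\ref{thm:unbalanced} to $X$ with $t = \max\{k,\ell,t_0\} \le s/2 + D + t_0$. This gives
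$$\max\big\{ r_k(X), b_\ell(X) \big\} \ge \Gamma^{-t^2} \ge F(s,d)$$
if $C_1$ is large enough. We may therefore assume that both colours have density more than $1/3 + \eps$.

Call $v \in X$ \emph{red} if $|X \cap N_R(v)| \ge \theta_d|X|$, and \emph{blue} if $|X \cap N_B(v)| \ge \theta_{-d}|X|$. Every vertex is red or blue. Moreover, by our assumption on the densities, at least $\eps|X|/2$ vertices are red if $d = D$, and at least $\eps|X|/2$ are blue if $d = -D$. Swapping the colours if necessary, we may thus assume that $d > -D$ and that at least $\eps|X|/2$ vertices are red.

Apply the induction hypothesis for $(k-1,\ell)$ to $X \cap N_R(v)$, for each red vertex $v$. Either $b_\ell(X) \ge \theta_d^{\,\ell} F(s-1,d-1)$ or, by~\eqref{eq:rec}, we have $r_k(X) \ge (\eps/2)\theta_d^{k-1} F(s-1,d-1)$. Since $k,\ell \le (s+D)/2$, both of these bounds are at least
$$\frac{\eps}{2} \, \theta_d^{(s+D)/2} F(s-1,d-1) = \frac{\eps}{2} \, \theta_d^{D/2} \, \Gamma^{-1/4} \sigma_{d-1}^{1/2} \, e^{C_1} F(s,d) \ge F(s,d)$$
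if $C_1$ is large enough, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a red-blue colouring of $E(K_n)$, add loops of arbitrary colours, and apply Lemma~\ref{lem:diagonal} with $k = \ell = t$. We obtain $\Gamma^{-t^2 - O(t)} n^t$ monochromatic sequences of length $t$, of which at most $t^2n^{t-1}$ repeat a vertex. Dividing by $t!\binom{n}{t}$ and letting $n \to \infty$ proves the theorem.
\end{proof}

\section{The proof of Theorem~\ref{thm:total}}\label{sec:total}

In this section there are no loops, and logarithms are base $2$. Set $\eps = 10^{-17}$, let $T$ be a large integer, and suppose that a colouring of the complete graph on a set $V$ of size $2^T$ has at most $2^{(1/4+\eps)T^2}$ monochromatic cliques. We will obtain a contradiction. This proves Theorem~\ref{thm:total} with the constant $\eps/2$, on taking $T = \lfloor \log n \rfloor$.

For $X \subset V$, let $\cP(X)$ be the number of pairs $(K,L)$ such that $K$ is an ordered red clique in $X$, $L$ is an ordered blue clique in $X$, and $|K| + |L| \le 2\log|X|$. By our assumption,
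\begin{equation}\label{eq:few}
\cP(V) \le 2^{(1/2 + 3\eps)T^2}.
\end{equation}

We first recall why the bound of~\cite{FKK} holds. Let $X_1$ be a set of size $2^S$. For each $x_1 \in X_1$, fix a colour and a set $X_2 \subset X_1$ of exactly $2^{S-1}$ neighbours of $x_1$ in that colour. Repeating this inside $X_2$, and so on, we obtain $2^{S(S+1)/2}$ sequences $(x_1,\dots,x_S)$, in which $x_i \in X_i$ and $X_i$ is determined by $x_{<i} = (x_1,\dots,x_{i-1})$. Let $\cF(X_1)$ be the family of those that have the most common sequence of colours, so that
\begin{equation}\label{eq:runs}
|\cF(X_1)| \ge 2^{S(S-1)/2}.
\end{equation}
Each position $i$ now has a colour, and each member of $\cF(X_1)$ splits into an ordered red clique and an ordered blue clique, which together determine it.

The idea is that, by~\eqref{eq:few}, the two cliques in a random member of $\cF(V)$ are nearly independent, even though the colours of the edges between them are prescribed. This forces there to be a large, almost monochromatic pair of sets. In such a pair we gain by finding books, as in the big blue steps of~\cite{CGMS}.

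\begin{lemma}\label{lem:jump}
Let $U,W \subset X$ with $|U| = |W| = 2^S \ge 2^{0.49T}$. If all but at most $|U||W|/200$ of the pairs in $U \times W$ are red edges, then
$$\cP(X) \ge 2^{S^2/2 + T^2/700}.$$
\end{lemma}

\begin{proof}
Let $U'$ be the set of vertices of $U$ with at least $0.99|W|$ red neighbours in $W$, so $|U'| \ge |U|/2$. Set $m = \lfloor T/200 \rfloor$ and $r = \binom{T+2m}{2m} \le 2^{0.085T}$. By the Erd\H{o}s--Szekeres bound~\cite{ESz}, every $r$-subset of $U'$ contains a blue $K_T$ or a red $K_{2m}$. By double counting, if at least half of the $r$-subsets contain a member of some family of $k$-sets, then that family has size at least
\begin{equation}\label{eq:double}
\tfrac12 \big( |U'|/r \big)^k \ge 2^{0.4Tk - 1}.
\end{equation}
There are fewer than $2^{0.4T^2-1}$ blue cliques, so at least half of the $r$-subsets contain a red $K_{2m}$.

Given a red $K_{2m}$ in $U'$, at least half of the vertices of $W$ are joined in red to all but at most $m/25$ of its vertices. Each of these is joined in red to the whole of a random $m$-subset of the clique with probability at least $(24/25)^m \ge 2^{-m/10}$. Some $m$-subset is therefore the spine of a red book with $2^{S'}$ pages in $W$, where $S' = \lfloor S - 1 - m/10 \rfloor$. By~\eqref{eq:double}, there are at least $2^{0.4Tm-1}$ such spines. Applying~\eqref{eq:runs} to the pages, and placing the spine at the start of the red clique, we obtain
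$$\log\cP(X) \ge 0.4Tm - 1 + \frac{S'(S'-1)}{2} \ge \frac{S^2}{2} + 0.3Tm - O(T) \ge \frac{S^2}{2} + \frac{T^2}{700},$$
as claimed.
\end{proof}

In the proof below, $H$ denotes entropy and $I$ denotes mutual information.

\begin{proof}[Proof of Theorem~\ref{thm:total}]
Let $(x_1,\dots,x_T)$ be a uniformly random member of $\cF(V)$, and let $K$ and $L$ be its red and blue subsequences. We write $K_{<i}$ and $L_{<i}$ for their parts in positions before $i$. Recall that $\log|X_i| = T + 1 - i$. By~\eqref{eq:runs}, the numbers
$$\delta_i = \log|X_i| - H(x_i \mid x_{<i}) \ge 0$$
have sum at most $T$. Since $H(K),H(L) \le (1/4 + \eps + o(1))T^2$, we also have $I(K;L) \le 3\eps T^2$.

Set $w = \lfloor 10^{-5}T \rfloor$, and divide the first $50000w$ positions into intervals of length $w$. Say that a colour is present in an interval if it occupies at least $w/10$ of its positions. If blue were present in no interval, then
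$$H(K) \ge \sum_{i \text{ red}} H(x_i \mid x_{<i}) \ge \Big( \frac38 - \frac{1}{20} - o(1) \Big) T^2,$$
which is false. The same applies to red, and some colour is present in each interval. Swapping the colours if necessary, we may thus assume that red is present in some interval and blue is present in the next.

By the chain rule,
$$I(K;L) = \sum_{i \text{ red}} I(x_i; L \mid K_{<i}) \qquad \text{and} \qquad I(x_i; L \mid K_{<i}) = \sum_{j \text{ blue}} I(x_i; x_j \mid K_{<i},L_{<j}).$$
By averaging, there is a red position $i$ in the first of our two intervals such that
$$I(x_i; L \mid K_{<i}) + \delta_i \le 40\eps T^2/w \le 10^{-5}w.$$
At least $w/20$ blue positions $j$ in the second interval satisfy $\delta_j \le w$, and for one of these
$$I(x_i; x_j \mid Z) \le 2 \cdot 10^{-4}, \qquad \text{where } Z = (K_{<i},L_{<j}).$$
Note that $Z$ determines $x_{<i}$, and hence the set $X_i$, which contains both $x_i$ and $x_j$. Moreover,
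\begin{align*}
H(x_i \mid Z) & \ge H(x_i \mid K_{<i}) - I(x_i; L \mid K_{<i}) \ge \log|X_i| - w, \\
H(x_j \mid Z) & \ge H(x_j \mid x_{<j}) \ge \log|X_i| - 3w.
\end{align*}
Call a value of $Z$ \emph{good} if, conditional on it, the distributions $\mu$ and $\nu$ of $x_i$ and $x_j$ both have entropy at least $\log|X_i| - 12w$, and the mutual information of $x_i$ and $x_j$ is at most $10^{-3}$. By Markov's inequality, $Z$ is good with probability at least $1/4$.

Fix a good value. The edge $x_ix_j$ is always red, so by the data processing inequality the red edges have $(\mu \times \nu)$-measure at least $2^{-0.001} \ge 0.999$. Set $S = \log|X_i| - 25w - 1$, and note that $S \ge 0.49T$. If the vertices with $\mu(v) > 2^{-S-1}$ have total measure $\rho$, then $\mu$ has entropy at most $1 + \log|X_i| - 25\rho w$, and so $\rho \le 1/2$. The same holds for $\nu$. Conditioning $\mu$ and $\nu$ to avoid these vertices, we obtain two distributions with atoms at most $2^{-S}$, whose product gives the red edges measure at least $0.996$. Each is a convex combination of uniform distributions on sets of size $2^S$, so there are sets $U,W \subset X_i$ to which Lemma~\ref{lem:jump} applies. It follows that
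\begin{equation}\label{eq:gain}
\log\cP(X_i) \ge \frac{S^2}{2} + \frac{T^2}{700} \ge \frac{(\log|X_i|)^2}{2} + \frac{T^2}{1000}.
\end{equation}

Finally, by~\eqref{eq:runs}, each value of $x_{<i}$ has probability at most $2^T \prod_{k<i} |X_k|^{-1}$. Hence~\eqref{eq:gain} holds for at least
$$2^{-T-2} \prod_{k<i} |X_k| \ge 2^{T^2/2 - (\log|X_i|)^2/2 - T - 2}$$
values of $x_{<i}$. For each of these, we may place $K_{<i}$ and $L_{<i}$ in front of the two cliques in any pair counted by $\cP(X_i)$, and the resulting pairs are all distinct. Thus
$$\log\cP(V) \ge \frac{T^2}{2} + \frac{T^2}{1000} - T - 2,$$
which contradicts~\eqref{eq:few}.
\end{proof}

\appendix

\section{The proof of Lemma~\ref{lem:calc}}\label{app}

Logarithms are again natural. For $\gamma \in (0,1)$, define
$$u(\gamma) = \log\frac1\gamma + \frac{2(1-\gamma)}{3} \qquad \text{and} \qquad v(\gamma) = \log\frac{1}{1-\gamma} - \frac{2\gamma}{5}.$$

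\begin{obs}\label{obs:tariff}
$\big( 1,0,u(\gamma),v(\gamma) \big)$ is a tariff for every $\gamma \in (0,1)$.
\end{obs}

\begin{proof}
Since $\tau = 3/5$ and $\beta = 1 - \alpha$, the left-hand side of~\eqref{def:tariff} is equal to
$$\frac{3\alpha}{5}\log\frac\gamma\alpha + \beta\log\frac{1-\gamma}{\beta} - \frac25(\alpha - \gamma).$$
By the inequality $\log s \le s - 1$, this is at most $\frac35(\gamma - \alpha) + (\alpha - \gamma) - \frac25(\alpha - \gamma) = 0$.
\end{proof}

We will use the following values of $u$ and $v$, all of which are rounded up.
$$
\begin{array}{c|cccccccc}
\gamma & 0.1 & 0.3 & 0.4 & 0.5 & 0.6 & 0.7 & 0.75 & 0.9 \\ \hline
u(\gamma) & 2.9026 & 1.6707 & 1.3163 & 1.0265 & 0.7775 & 0.5567 & 0.4544 & 0.1721 \\
v(\gamma) & 0.0654 & 0.2367 & 0.3509 & 0.4932 & 0.6763 & 0.9240 & 1.0863 & 1.9426
\end{array}
$$

\begin{proof}[Proof of Lemma~\ref{lem:calc}]
Note that increasing $c_B$ or $c_R$ preserves~\eqref{def:tariff}. It is immediate that $Q_3$ is a tariff, and adding it to the tariff with $\gamma = 1/2$ shows that $Q_0$ is too.

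Define $G_R$ and $G_B$ by linear interpolation between $G_R(0) = G_B(0) = 0$ and the following values.
$$
\begin{array}{c|cccccc}
a & 0.15 & 0.27 & 0.44 & 0.585 & 0.815 & 1 \\ \hline
G_R(a) & 0.010 & 0.064 & 0.218 & 0.396 & 0.754 & 1.087 \\
\gamma & 0.1 & 0.3 & 0.5 & 0.6 & 0.7 & 0.75
\end{array}
$$
$$
\begin{array}{c|ccccc}
b & 0.145 & 0.265 & 0.425 & 0.58 & 0.82 \\ \hline
G_B(b) & 0.025 & 0.121 & 0.331 & 0.596 & 1.080 \\
\gamma & 0.9 & 0.75 & 0.6 & 0.5 & 0.4
\end{array}
$$
In each column of the first of these tables we have $a\,u(\gamma) \le 0.455$ and $a\,v(\gamma) \le G_R(a)$, and in each column of the second we have $b\,u(\gamma) \le G_B(b)$ and $b\,v(\gamma) \le 0.288$. By Observation~\ref{obs:tariff}, $Q_1$ and $Q_2$ are therefore tariffs at the listed points. This is trivially true at $0$ as well, and so it holds at all points, by taking convex combinations. Finally, summing the areas of the trapezia gives
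$$\int_0^1 G_R = 0.3762175 \qquad \text{and} \qquad \int_0^{0.82} G_B = 0.319695,$$
as required.
\end{proof}

\end{document}
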